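# Petrie's conjecture for Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex projective variety with a nontrivial $\mathbb C^*$-action and an ample line bundle of degree one is a projective space. Consequently, a compact Kähler manifold with the integral cohomology ring of $\mathbb{CP}^n$ and a nontrivial holomorphic circle action is $\mathbb{CP}^n$ with a linear action. This settles the Kähler case of Petrie's conjecture in every dimension, with no assumption on the fixed set. The starting point is Knutson's positive degree formula for iterated Białynicki-Birula decompositions.

## 1. Introduction

Petrie [Pe] conjectured in 1972 that a closed manifold homotopy equivalent to $\mathbb{CP}^n$ with a nontrivial circle action has the Pontryagin classes of $\mathbb{CP}^n$. Tolman [To, Question 1] asked a version for Hamiltonian actions and Chern classes. H. Li [Li2] conjectured that a Hamiltonian circle manifold with isolated fixed points and the integral cohomology ring of $\mathbb{CP}^n$ has standard Chern classes.

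### Previous results

To our knowledge, all previous results bound the dimension or impose an extra hypothesis, even for holomorphic actions on Kähler manifolds.

* **Smooth actions.** Petrie's conjecture holds for $n\le4$ (Dejter, James) and for at most four fixed components (Wang, Yoshida, Tsukada–Washiyama, Masuda); see the introduction of [De]. It holds when there is an invariant almost complex structure with standard $c_1$ (Hattori [Ha]), or an effective action of a torus of rank greater than $(n+1)/4$ (Dessai–Wilking [DW]).
* **Hamiltonian actions.** Tolman's question is answered for $n=3$ [To], for $n=4$ with five fixed points [GS, JT], and for two fixed components [LT]. H. Li treats three components with isolated extrema [Li1], and $n+1$ fixed points when the length of the moment interval is a weight [Li2]. P. Li [PL] treats isolated fixed points and $n\not\equiv3 \pmod 4$, assuming an invariant smooth symplectic hypersurface whose complement is a homology cell.
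* **Kähler manifolds without an action.** Fujita [Fu] conjectured that a Fano manifold with the integral cohomology ring of $\mathbb P^n$ is $\mathbb P^n$. This is known for $n\le6$ [Fu, LW]; see [Deb].

### New results

**Theorem A.** *Let $X$ be a smooth connected complex projective variety of dimension $n$, and let $L$ be an ample line bundle with $L^n=1$. If $X$ admits a nontrivial algebraic $\mathbb C^*$-action, then $(X,L)\cong(\mathbb P^n,\mathcal O(1))$.*

Nothing is assumed about the cohomology of $X$, the fixed set, or the sections of $L$.

**Theorem B.** *Let $X$ be a compact Kähler manifold with the integral cohomology ring of $\mathbb{CP}^n$ and a nontrivial holomorphic circle action. Then $X$ is equivariantly biholomorphic to $\mathbb{CP}^n$ with a linear action. In particular $c(X)=(1+h)^{n+1}$ and $p(X)=(1+h^2)^{n+1}$, where $h$ is the positive generator of $H^2(X;\mathbb Z)$.*

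Thus the conjectures of Petrie and H. Li hold for holomorphic actions on Kähler manifolds. We make no claim about general smooth or symplectic actions.

**Corollary C.** *For any counterexample $X$ to Fujita's conjecture, $\operatorname{Aut}^0(X)$ is unipotent.*

### Method

Knutson [Kn] repeatedly passes from a variety to the boundary of its open Białynicki-Birula cell. This writes the degree as a sum of positive integers indexed by chains of subvarieties. He assumes isolated fixed points and a very ample line bundle. We show in §3 that the positivity and integrality survive without these assumptions. In degree one there is then a single chain, and all its multiplicities are one.

The members of the chain could still have cusps. To exclude them we apply Nakano vanishing to the local cohomology of the chain (§5). This lets us construct homogeneous coordinates, working from both ends towards the middle (§6). At most one fixed component is left over, and an argument with roots of unity handles it (§7).

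## 2. Conventions and quoted results

Put $G=\mathbb C^*$. Cohomology groups of equivariant sheaves, and their fibres at fixed points, are graded by weight. A function has weight $u$ if $f(ty)=t^uf(y)$. A subscript $u$ denotes the part of weight $u$.

For a point $y$ of a projective $G$-variety, let $y_0$ and $y_\infty$ be the limits of $ty$ as $t\to0$ and $t\to\infty$. For an equivariant line bundle $M$ and a fixed point $y$, let $a_M(y)$ be the weight of $M|_y$. We fix a linearization of $L$, which exists because $X$ is smooth, and write $a=a_L$. Degrees are taken with respect to $L$.

Besides Hodge theory, hard Lefschetz and Riemann–Roch, we use the following results for a smooth projective $n$-fold $X$ with $L$ ample.

* **Białynicki-Birula decomposition** [BB, Fr]. Each component $F$ of $X^G$ is smooth, and so is its cell $S_F=\{y:y_0\in F\}$. The map $y\mapsto y_0$ makes $S_F$ a bundle of affine spaces over $F$. Each fibre has homogeneous coordinates whose weights are the positive weights of $\Omega_X|_F$. Moreover $b_k(X)=\sum_F b_{k-2\operatorname{codim}S_F}(F)$.
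* **Kodaira–Akizuki–Nakano vanishing.** $H^q(X,\Omega^p_X\otimes L)=0$ for $p+q>n$.
* **Kobayashi–Ochiai** [KO, Theorem 1.1]. If $L^n=1$ and $h^0(L)\ge n+1$, then $(X,L)\cong(\mathbb P^n,\mathcal O(1))$.

The next lemma is essentially [Kn, Lemma 2.1].

**Lemma 1.** *Let $M$ be an equivariant line bundle on a projective $G$-variety, $\sigma$ a section of weight $u$, and $y$ a point.*

1. *If $u<a_M(y_0)$, then $\sigma(y)=0$.*
2. *If $u=a_M(y_0)$, then $\sigma(y)\ne0$ if and only if $\sigma(y_0)\neq0$.*
3. *The pullback of $M$ to $\mathbb P^1$ by the orbit map of $y$ has degree $a_M(y_\infty)-a_M(y_0)$. This is positive if $M$ is ample and $y$ is not fixed.*

*Proof.* On the two standard charts of $\mathbb P^1$, the pullback has homogeneous generators $e_0,e_\infty$ of weights $a_M(y_0),a_M(y_\infty)$. The coordinate $t$ has weight one. So $\sigma$ pulls back to a constant multiple of $t^{u-a_M(y_0)}e_0$, and $e_\infty$ is a nonzero multiple of $t^{a_M(y_\infty)-a_M(y_0)}e_0$. All three claims follow. ∎

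## 3. Degree one forces a single chain

**Lemma 2.** *Let $Y$ be an irreducible projective variety of dimension $m$, possibly singular, with a nontrivial $G$-action and an ample equivariant line bundle $L$ of degree one. Let $F$ be the set of fixed points where $a$ takes its least value $a_{\min}$. Put*
$$Y^\circ=\{y:y_0\in F\},\qquad B=Y\setminus Y^\circ,\qquad \pi(y)=y_0\ \ (y\in Y^\circ).$$

1. *$Y^\circ$ is open, $F$ is irreducible, and $\pi:Y^\circ\to F$ is an affine morphism. There is an equivariant isomorphism $\theta:\pi^*(L|_F)\to L|_{Y^\circ}$ that is the identity on $F$.*
2. *$B$ is irreducible, $\dim B=m-\dim F-1$, and $\deg B=\deg F=1$. The closure of a general fibre of $\pi$ has degree one.*
3. *If $F$ is a point, then $\theta$ extends to a section of $L$ of weight $a_{\min}$ on the normalization of $Y$. Its divisor is a prime divisor $D$ with multiplicity one, $D$ is the preimage of $B$, and $D\to B$ is finite and birational.*

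*Proof.* Embed $Y$ by a homogeneous basis of $H^0(Y,L^K)$, with $K$ large. By Lemma 1, no basis element has weight less than $Ka_{\min}$, and the basis elements $\sigma_i$ of weight $Ka_{\min}$ have common zero set $B$. The map $\pi$ is the linear projection onto these coordinates. So it is a morphism, and its image $F$ is irreducible.

The preimage of $F\cap\{\sigma_i\ne0\}$ is $\{\sigma_i\neq0\}=\operatorname{Spec}Q$. Here $Q$ is nonnegatively graded, and $Q_0=Q/Q_{>0}$ is the coordinate ring of $F\cap\{\sigma_i\ne0\}$. The bundle $L$ corresponds to an invertible graded $Q$-module $J$, and $J/Q_{>0}J$ has pure weight $a_{\min}$. By graded Nakayama, $J_{a_{\min}}\cong J/Q_{>0}J$ and the map
$$Q\otimes_{Q_0}J_{a_{\min}}\to J$$
is onto. A surjection of invertible modules is an isomorphism. These maps glue to $\theta$, proving (1).

Let $\Gamma$ be the normalization of the closure of the graph of $\pi$ in $Y\times F$. Let $H$ and $M$ be the pullbacks of $L$ and $L|_F$ to $\Gamma$. Both are nef, and $H+M$ is ample. View $\theta$ as a rational section of $H\otimes M^{-1}$. For all $i$ we have
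$$\sigma_i=\theta^K\cdot(\sigma_i|_F).$$
The sections $\sigma_i|_F$ generate $M^K$, so $\theta^K$ is regular. Since $\Gamma$ is normal, $\theta$ is regular. Its divisor $E\sim H-M$ has support exactly the preimage of $B$.

Put $d=\dim F$. Since the action is nontrivial, $B\neq\emptyset$ and $d<m$. Write $E=\sum_i e_iE_i$ with $E_i$ prime. As $M^{d+1}=0$,
$$1=H^m=\sum_i e_i\sum_{k=0}^{d}H^{m-1-k}M^kE_i. \tag{1}$$
When $d=0$, this is the recursion in Knutson's degree formula.

All the intersection numbers in (1) are nonnegative integers. Each inner sum is positive, because $(H+M)^{m-1}E_i>0$. Hence $E$ is a prime divisor with multiplicity one, and exactly one term is nonzero. For a general fibre $\Gamma_\xi$ of $\Gamma\to F$, the term with $k=d$ equals
$$H^{m-d}M^d=\deg F\cdot(H^{m-d}\cdot\Gamma_\xi)>0.$$
So this term is one and the others vanish. In particular $F$ and the closure of a general fibre of $\pi$ have degree one.

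The set $B$ is the image of $E$, so it is irreducible. Let $b=\dim B$. The map $E\to B\times F$ is finite, so $m-1\le b+d$. Since $E$ maps onto $B$, we also have $H^b(H+M)^{m-1-b}E>0$. Thus some term of (1) with $k\le m-1-b$ is nonzero, which gives $d\le m-1-b$.

Therefore $b=m-1-d$ and $E\to B\times F$ is onto. Finally,
$$1=H^bM^dE=\deg(E\to B\times F)\cdot\deg B\cdot\deg F.$$
This proves (2) and (3). ∎

From now until the end of §7, $(X,L)$ is as in Theorem A. If $n=1$, then $X$ has a dense orbit and is $\mathbb P^1$. So assume $n\ge2$.

Apply Lemma 2 to $X$, then to its boundary $B$, and so on until the action becomes trivial. We obtain the following structure.

**Proposition 3.** *The fixed components $F_0,\dots,F_s$, where $s\geq1$, have degree one and distinct weights $a_0<\dots<a_s$. Put*
$$d_j=\dim F_j,\qquad c_j=\sum_{k<j}(d_k+1).$$
*Then $c_s+d_s=n$. The set $Y_j=\{y:a(y_0)\ge a_j\}$ is closed and irreducible, of degree one and codimension $c_j$. The cell of $F_j$ is $S_j=Y_j\setminus Y_{j+1}$, where $Y_{s+1}=\emptyset$.* ∎

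In particular, the integer intervals $[c_j,c_j+d_j]$ partition $\{0,\dots,n\}$. Let $\pi_j:S_j\to F_j$ be the limit map, and write
$$\Omega_X|_{F_j}=\Omega_{F_j}\oplus U_j\oplus V_j^*,$$
where $U_j$ and $V_j$ have positive weights. The bundle $V_j$ is the restriction to $F_j$ of the normal bundle of $S_j$, and has rank $c_j$.

**Reversal.** Replacing $t$ by $t^{-1}$ reverses the order of the components. It replaces $c_j$ by $n-c_j-d_j$ and exchanges the lists of weights of $U_j$ and $V_j$. Hence
$$Z_j=\{y:a(y_\infty)\le a_j\}$$
is closed and irreducible, of degree one and dimension $c_j+d_j$. By Lemma 1(3), $Y_j\cap Z_j=F_j$.

Call $j$ **high** if $c_j>n/2$, and **low** if $c_j+d_j<n/2$. Reversal exchanges these notions. At most one index is neither high nor low.

**Lemma 4.** *Let $1\le j\le s$ and $g=a_j-a_{j-1}$. Let $A$ be a general fibre of $\pi_{j-1}$.*

1. *We have $\bar A=A\cup Y_j$. The complement of $A$ in the normalization of $\bar A$ is a prime divisor $D$. A nonzero function on $A$ of weight $w>0$ has a pole along $D$ of order $k\ge1$, with $kg\le w$. In particular, all weights of $U_{j-1}$ are at least $g$.*
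2. *Suppose that $j<s$, that $F_j$ is a point, and that $g$ is a weight of $U_{j-1}$. Then $g$ occurs once, and all other weights of $U_{j-1}$ are at least $a_{j+1}-a_{j-1}$.*

*Proof.* (1) By Lemma 2(2), $\bar A$ has degree one, so Lemma 2 applies to $\bar A$. Its lowest fixed locus is a point. Its boundary lies in $Y_j$ and has dimension $\dim A-1=\dim Y_j$, so it equals $Y_j$. Take $\theta$ and $D$ from Lemma 2(3).

A nonzero function $f$ of weight $w>0$ is nonconstant, so it has a pole along $D$ of some order $k\ge1$. Then $f\theta^k$ is a section of $L^k$ of weight $w+ka_{j-1}$ that does not vanish identically on $D$. Lemma 1(1) gives $w+ka_{j-1}\ge ka_j$.

(2) Let $f_1$ be a coordinate on $A$ of weight $g$. By (1) it has a simple pole. The finite birational map $D\to Y_j$ is an isomorphism over the smooth open set $S_j$. The section $f_1\theta$ has weight $a_j$ and is not identically zero on $S_j$. By Lemma 1(2), it vanishes nowhere on $S_j$.

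Let $f\neq0$ be a function on $A$ of weight $w$, where $0<w<a_{j+1}-a_{j-1}$. Let $k$ be its pole order. Then $f/f_1^k$ restricts to a nonzero regular function on the affine space $S_j$, of weight $w-kg<a_{j+1}-a_j$. By (1) for the index $j+1$, this function is a constant $\lambda$, and $w=kg$.

So every nonzero function of weight $w$ has pole order exactly $w/g$. The function $f-\lambda f_1^k$ has weight $w$ and smaller pole order, so it is zero. Hence no coordinate other than $f_1$ has weight below $a_{j+1}-a_{j-1}$. ∎

## 4. Linear sections

**Lemma 5.** *We have $H^q(X,L^k)=0$ for $0<q<n$ and all $k\in\mathbb Z$. If $j$ is high, then $\chi_{\rm top}(F_j)\ge d_j+1$.*

*Proof.* In the formula $b_k(X)=\sum_j b_{k-2c_j}(F_j)$, different components contribute in disjoint ranges of degrees.

If $d_0=0$, then $b_2(X)=b_0(F_1)=1$. Otherwise $1\le d_0\le n-1$, and hard Lefschetz gives $b_2(X)\le b_{2d_0}(X)=1$. So $K_X$ is numerically a multiple of $L$. Its weight is positive on $F_0$ and negative on $F_s$. By Lemma 1(3), it has negative degree on a general orbit closure. Thus $-K_X$ is ample, and Kodaira vanishing gives the first claim.

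If $j$ is high, then $b_{2c_j-1}(X)=0$ and $2c_j-1\ge n$. By hard Lefschetz, all higher odd Betti numbers of $X$ vanish. So $F_j$ has no odd cohomology, which gives the second claim. ∎

It follows that $R=\bigoplus_{k\ge0}H^0(X,L^k)$ is a Cohen–Macaulay ring of dimension $n+1$.

**Lemma 6.** *Suppose $x_1,\dots,x_r\in H^0(X,L)$, with $r\le n$, define a subscheme $Y$ of codimension $r$. Then they form a regular sequence in $R$, the scheme $Y$ is integral and Cohen–Macaulay, and $R/(x_1,\dots,x_r)$ embeds in $\bigoplus_kH^0(Y,L^k)$. If $r<n$, then $H^0(X,L)\to H^0(Y,L)$ is onto.*

*Proof.* The sequence is regular because $R$ is Cohen–Macaulay. The complete intersection $Y$ is Cohen–Macaulay of degree $L^n=1$. So it is irreducible and generically reduced, hence integral. The quotient ring has positive depth, which gives the embedding. The last claim follows from the Koszul resolution and Lemma 5. ∎

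## 5. The Cousin complex and Nakano vanishing

Local cohomology along Białynicki-Birula cells is a standard tool [Ke, Wu, Te]. For a single chain it takes a simple form.

**Lemma 7.** *Let $\mathcal E=\Omega_X^p\otimes L^k$. Then $H^\bullet(X,\mathcal E)$ is the cohomology of a complex of graded vector spaces with terms*
$$C^q=H^q_{S_j}(X\setminus Y_{j+1},\mathcal E)\qquad(c_j\le q\le c_j+d_j).$$
*The only differentials that can be nonzero are $C^{c_j-1}\to C^{c_j}$. Such a differential factors through the map $C^{c_j-1}\to H^{c_j-1}(X\setminus Y_j,\mathcal E)$ that forgets supports.*

*Define a graded bundle on $F_j$ by*
$$\mathcal B_j=\bigoplus_{\alpha+\beta-\gamma=p-c_j}\Omega_{F_j}^\alpha\otimes\Lambda^\beta U_j\otimes\Lambda^\gamma V_j\otimes\operatorname{Sym}U_j\otimes\operatorname{Sym}V_j\otimes L^k. \tag{2}$$
*For $c_j\le q\le c_j+d_j$,*
$$\dim C^q_u\le h^{q-c_j}\big(F_j,(\mathcal B_j)_u\big),$$
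*with equality if $F_j$ is a point or if $u=ka_j$.*

*Proof.* The cell $S_j$ is smooth and closed in $X\setminus Y_{j+1}$, of codimension $c_j$. Let $N$ be its normal bundle. The local cohomology sheaves of $\mathcal E$ along $S_j$ vanish outside degree $c_j$. In that degree, the order of pole gives an exhaustive increasing filtration with quotients
$$\mathcal Q_i=\mathcal E|_{S_j}\otimes\det N\otimes\operatorname{Sym}^iN\qquad(i\ge0).$$

Since $\pi_j$ is affine, the cohomology of $\mathcal Q_i$ is that of $\pi_{j*}\mathcal Q_i$. Filter this sheaf by powers of the ideal of $F_j$ in $S_j$. The filtration is finite in each weight, and its quotients are $\mathcal Q_i|_{F_j}\otimes\operatorname{Sym}^lU_j$. The sum of these quotients over $i$ and $l$ is $\mathcal B_j$, because
$$\Lambda^{c_j-\gamma}V_j^*\otimes\det V_j\cong\Lambda^\gamma V_j.$$

Only finitely many pairs $(i,l)$ contribute to a given weight. The long exact sequences give the inequality. They also show that $H^q_{S_j}$ vanishes for $q\notin[c_j,c_j+d_j]$. If $F_j$ is a point, the quotients have no higher cohomology. If $u=ka_j$, only $i=l=0$ contributes. In both cases equality holds.

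The filtration by the $Y_j$ gives a spectral sequence from the groups $H^q_{S_j}$ to $H^q(X,\mathcal E)$. Its differential $d_r$ sends $(j,q)$ to $(j+r,q+1)$. Since the intervals $[c_j,c_j+d_j]$ are consecutive and disjoint, only $d_1$ can be nonzero, and only in the stated degrees. The map $d_1$ forgets supports and then applies the connecting homomorphism. ∎

**Proposition 8.** *If $j$ is high, then $(F_j,L)\cong(\mathbb P^{d_j},\mathcal O(1))$, and $g=a_j-a_{j-1}$ is a weight of $U_{j-1}$.*

*Proof.* Write $c=c_j$, $d=d_j$ and $F=F_j$. For $0\le p\le d$, take the part of weight $a_j$ of the complex for $\Omega_X^{c+p}\otimes L$. By Lemma 7:

* For $0\le q\le d$, the term $C^{c+q}_{a_j}$ has dimension $h^q(F,\Omega_F^p\otimes L)$.
* The term $C^{c+d+1}_{a_j}$ is zero. Indeed, either $j=s$, or all weights of $\mathcal B_{j+1}$ are at least $a_{j+1}$.
* The term $C^{c-1}_{a_j}$ is zero unless $p=0$ and $g$ is a weight of $U_{j-1}$. Indeed, in $\mathcal B_{j-1}$ we have $\alpha+\beta-\gamma=d_{j-1}+1+p$ and $\alpha\le d_{j-1}$, so $\beta\ge p+1$. The bundle $L$ contributes weight $a_{j-1}$, and each factor $U_{j-1}$ contributes at least $g$ by Lemma 4(1).

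Since $2c>n$, Nakano vanishing gives $H^{c+q}(X,\Omega_X^{c+p}\otimes L)=0$ for all $p,q\ge0$. Therefore $H^q(F,\Omega^p_F\otimes L)=0$ for $(p,q)\ne(0,0)$. If $g$ is not a weight of $U_{j-1}$, then also $H^0(F,L)=0$.

Now use Riemann–Roch, the identity $\sum_p(-1)^p\operatorname{ch}(\Omega_F^p)\operatorname{td}(F)=c_d(T_F)$, and Lemma 5:
$$h^0(F,L)=\sum_p(-1)^p\chi(F,\Omega_F^p\otimes L)=\chi_{\rm top}(F)\ge d+1.$$
So $g$ is a weight of $U_{j-1}$. Since $\deg F=1$, the Kobayashi–Ochiai theorem identifies $(F,L)$. ∎

## 6. Constructing homogeneous coordinates

A **frame at $j$** is a subspace $W_j\subset H^0(X,L)_{a_j}$ of dimension $d_j+1$ with no base point on $F_j$. A frame defines a finite map $F_j\to\mathbb P^{d_j}$ of degree one, which is therefore an isomorphism.

Suppose frames $W_k$ exist for all $k<j$. By Lemma 1, their common zero set is $Y_j$. Their total dimension is $c_j$, so by Lemma 6 they cut out $Y_j$ as a reduced complete intersection. In particular,
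$$V_j\cong\bigoplus_{k<j}W_k^*\otimes L|_{F_j}. \tag{3}$$
Symmetrically, frames at all $k>j$ cut out $Z_j$.

**Proposition 9.** *There is a frame at every low index and at every high index.*

*Proof.* By reversal it suffices to treat low indices. These form an initial segment, so we use induction. Let $j$ be low and suppose frames exist at all $k<j$. Put $c=c_j$. Let $x_0,\dots,x_{c-1}$ be the concatenation of bases of $W_0,\dots,W_{j-1}$.

Suppose first that $d_j\ge1$. Proposition 8 for the reversed action gives $(F_j,L)\cong(\mathbb P^{d_j},\mathcal O(1))$. By Lemma 2(1), sections of $L$ on $F_j$ extend to sections of weight $a_j$ on $S_j$. These extend to $Y_j$, because $Y_j$ is Cohen–Macaulay and $Y_{j+1}$ has codimension $d_j+1\ge2$ in it. By Lemma 6 they lift to $X$, and the lifts can be taken of weight $a_j$. This gives a frame.

If $j=0$ and $d_0=0$, Lemma 2(3) gives a frame.

It remains to treat the case where $F_j$ is a point and $j\ge1$. Since $j$ is low, $j<s$. Put $g=a_j-a_{j-1}$.

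**Step 1: a nonzero differential.** Take the part of weight $g$ of the complex for $\Omega_X^{c-1}$.

The space $\mathcal B_j$ contains $V_j$, as the term $\beta=0$, $\gamma=1$ of (2). By (3), $g$ is a weight of $V_j$. Hence $C^c_g\ne0$.

Next, $c_{j+1}=c+1$, so every term of $\mathcal B_{j+1}$ has $\gamma\ge2$. Apply Proposition 8 and Lemma 4(2) to $F_j$ for the reversed action. They show that all weights of $V_{j+1}$ but one, counted with multiplicity, are at least $a_{j+1}-a_{j-1}>g$. Hence $C^{c+1}_g=0$.

The connected group $G$ acts trivially on $H^\bullet(X,\mathbb C)$. By the Hodge decomposition, $H^c(X,\Omega_X^{c-1})_g=0$. Therefore
$$C_g^{c-1}\longrightarrow C_g^c\quad\text{is nonzero.} \tag{4}$$

**Step 2: $g$ is a weight of $U_{j-1}$.** Suppose not. By Lemma 4(1), all weights of $U_{j-1}$ then exceed $g$, so no factor $U_{j-1}$ occurs in $(\mathcal B_{j-1})_g$. The condition in (2) becomes $\alpha-\gamma=d_{j-1}$. This forces $\alpha=d_{j-1}$ and $\gamma=0$, so
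$$(\mathcal B_{j-1})_g=K_{F_{j-1}}\otimes(\operatorname{Sym}V_{j-1})_g.$$

If $d_{j-1}\ge1$, then by (3) this is a sum of bundles $K_{F_{j-1}}\otimes L^i$ with $i\ge1$. Their top cohomology vanishes by Serre duality. So $C^{c-1}_g=0$, contradicting (4).

If $d_{j-1}=0$, consider the equivariant morphism
$$\varphi=[x_0:\dots:x_{c-1}]:X\setminus Y_j\longrightarrow P=\mathbb P^{c-1}.$$
The preimage of $o=[0:\dots:0:1]$ is $S_{j-1}$. Pullback of forms gives a map
$$\varphi^*:H^{c-1}_{o}(P,\Omega_P^{c-1})_g\longrightarrow C^{c-1}_g. \tag{5}$$

The projective variety $Z_{j-1}$ lies in $X\setminus Y_j$ and has dimension $c-1$ and degree one. So $\varphi$ restricts to a finite birational map $Z_{j-1}\to P$, which is an isomorphism. Thus $\varphi$ has a section, and (5) is injective.

The source of (5) has dimension $\dim(\operatorname{Sym}T_oP)_g$. By Lemma 7, the target has dimension $\dim(\operatorname{Sym}V_{j-1})_g$. These agree by (3), so (5) is bijective.

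Pullback commutes with forgetting supports, and $H^{c-1}(P,\Omega_P^{c-1})_g=0$. Hence $C^{c-1}_g$ maps to zero in $H^{c-1}(X\setminus Y_j,\Omega_X^{c-1})$. By the factorization in Lemma 7, this contradicts (4).

**Step 3: the section.** Take a general point $\xi\in F_{j-1}$ and put $A=\pi_{j-1}^{-1}(\xi)$. Choose the basis of $W_{j-1}$ so that all its members except $x_{c-1}$ vanish at $\xi$. By Lemmas 1 and 4(1), the common zero set of $x_0,\dots,x_{c-2}$ is $A\cup Y_j=\bar A$. By Lemma 6, they cut out $\bar A$ as an integral Cohen–Macaulay scheme.

On $\bar A$, the section $x_{c-1}$ cuts out the reduced Cartier divisor $Y_j$. Since $S_j$ is smooth, $\bar A$ is smooth along $S_j$. So $\bar A$ is smooth outside $Y_{j+1}$, which has codimension two in it. By Serre's criterion, $\bar A$ is normal.

By Step 2, $A$ has a coordinate $f$ of weight $g$. By Lemma 4(1), $f$ has a simple pole along $Y_j$. Thus $fx_{c-1}$ is a section of $L$ on $\bar A$, of weight $a_j$, that does not vanish identically on $Y_j$. By Lemma 1(2), it is nonzero at $F_j$. By Lemma 6, it lifts to a section of weight $a_j$ on $X$. This section spans a frame at $j$. ∎

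## 7. Proof of Theorem A

The polynomial identity below is modelled on the cyclotomic quotients in Petrie's work [Pe].

By Proposition 9, there is an index $m$ such that a frame $W_j$ exists for every $j\ne m$. After reversing the action if necessary, $a_m-a_0\ge a_s-a_m$. Twist the linearization so that $a_0=0$. Then
$$0<a_s\le2a_m. \tag{6}$$
In particular $m\neq0$.

The function $k\mapsto h^0(X,L^k)$ is eventually a polynomial with leading term $k^n/n!$. So
$$\sum_{k\ge0}h^0(X,L^k)z^k=\frac{\psi(z)}{(1-z)^{n+1}},\qquad \psi\in\mathbb Z[z],\quad\psi(0)=\psi(1)=1.$$
We will prove that $\psi=1$ by computing the weight series
$$\Phi(\tau)=\sum_u\dim\big(R/(W_0)\big)_u\,\tau^u$$
in two ways. Here $u$ denotes weight, not degree.

**First computation.** The space $W=\bigoplus_{j\ne m}W_j$ has dimension $n-d_m$ and common zero set $Y_m\cap Z_m=F_m$. By Lemma 6, a basis of $W$ is a regular sequence in $R$. So $R/(W)$ has Hilbert series $\psi(z)/(1-z)^{d_m+1}$ with respect to degree.

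Also by Lemma 6, the degree $k$ part of $R/(W)$ embeds in $H^0(F_m,L^k)$. It therefore has pure weight $ka_m$. The ring $R/(W_0)$ is free over the polynomial ring on $\bigoplus_{j\ne0,m}W_j$, with a basis lifting a homogeneous basis of $R/(W)$. Hence its weight spaces are finite-dimensional, and
$$\Phi(\tau)=\frac{\psi(\tau^{a_m})}{\prod_{j=1}^s(1-\tau^{a_j})^{d_j+1}}.$$

**Second computation.** Choose a basis $x_0,\dots,x_{d_0}$ of $W_0$. Let $\xi\in F_0$ be the point where $x_1,\dots,x_{d_0}$ vanish, and put $A=\pi_0^{-1}(\xi)$. The common zero set of $x_1,\dots,x_{d_0}$ is $A\cup Y_1$, of codimension $d_0$. By Lemma 6, $R'=R/(x_1,\dots,x_{d_0})$ is a domain, and $A$ is the affine open set $\{x_0\ne0\}$ of $\operatorname{Proj}R'$.

So $\mathcal O(A)$ is the increasing union of the spaces $R'(k)/x_0^k$, where $R'(k)$ denotes the degree $k$ part of $R'$. The associated graded ring of this filtration is $R'/(x_0)=R/(W_0)$. This identification preserves weights, since $x_0$ has weight zero. But $\mathcal O(A)$ is a polynomial ring on generators of positive weights $w_i$. Hence
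$$\Phi(\tau)=\frac1{\prod_i(1-\tau^{w_i})}.$$

**Conclusion.** Comparing the two computations gives the polynomial identity
$$\psi(\tau^{a_m})\prod_i(1-\tau^{w_i})=\prod_{j=1}^s(1-\tau^{a_j})^{d_j+1}.$$
So every root of $\psi(\tau^{a_m})$ is a root of unity of order at most $a_s$. In particular, every root of $\psi$ is a root of unity.

Suppose $\psi$ has a root of order $k$. Since $\psi\in\mathbb Z[z]$, it vanishes at $e^{2\pi i/k}$. Then $\psi(\tau^{a_m})$ vanishes at $e^{2\pi i/(ka_m)}$, so $ka_m\le a_s$. By (6), $k\le2$.

As $\psi(1)\ne0$ and $\psi(0)=1$, it follows that $\psi=(1+z)^e$ for some $e\geq 0$. Now $\psi(1)=1$ forces $e=0$. Thus $h^0(X,L)=n+1$, and the Kobayashi–Ochiai theorem gives $(X,L)\cong(\mathbb P^n,\mathcal O(1))$. ∎

## 8. Proofs of Theorem B and Corollary C

Let $X$ be a compact Kähler manifold with the integral cohomology ring of $\mathbb{CP}^n$. Since $b_2=1$, a generator $h$ of $H^2(X;\mathbb Z)$ is a Kähler class. By Kodaira's embedding theorem, $X$ is projective and $h=c_1(L)$ with $L$ ample. The ring structure gives $L^n=1$.

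Since $H^1(X,\mathcal O_X)=0$, we have $\operatorname{Pic}X=\mathbb ZL$. So every automorphism preserves $L$, and $\operatorname{Aut}(X)$ is a closed algebraic subgroup of $\mathrm{PGL}(H^0(X,L^K))$ for large $K$.

Suppose a circle acts holomorphically and nontrivially. The Zariski closure of its image in $\operatorname{Aut}(X)$ is a nontrivial algebraic torus, so it contains a copy of $\mathbb C^*$. By Theorem A, $X\cong\mathbb P^n$. Every circle in $\mathrm{PGL}_{n+1}(\mathbb C)$ is conjugate into the diagonal torus, so the action is linear. This proves Theorem B.

If $X\not\cong\mathbb P^n$, Theorem A shows that the connected linear algebraic group $\operatorname{Aut}^0(X)$ contains no nontrivial torus. Such a group is unipotent. This proves Corollary C. ∎

**Remark.** Each hypothesis of Theorem A is needed. Smooth quadrics have $\mathbb C^*$-actions and degree two. Smooth del Pezzo surfaces of degree one satisfy every hypothesis except the existence of the action. Finally, the surface
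$$w^2+z^3+x^5y=0\quad\text{in }\mathbb P(1,1,2,3)$$
has the ample line bundle $\mathcal O(1)$ of degree one and the action $(x,y)\mapsto(t^{-1}x,t^5y)$. Its only singularity is of type $E_8$, so it is an integral homology manifold. Thus smoothness cannot be weakened to that condition.
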